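\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\g}{\mathfrak g}
\newcommand{\bb}{\mathfrak b}
\newcommand{\uu}{\mathfrak u}
\newcommand{\pp}{\mathfrak p}
\newcommand{\nn}{\mathfrak n}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\w}{\mathsf w}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title[The generalized Higman conjecture is false]
{Conjugacy classes in Sylow $p$-subgroups \\ of finite Chevalley groups of large rank}
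\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $U(q)$ be a Sylow $p$-subgroup of a finite Chevalley group $G(q)$, where $q$ is a power of a good prime $p$. The generalized Higman conjecture predicts that the class number $k(U(q))$ is a polynomial in $q$. It has been verified in rank at most $8$, apart from $E_8$. We prove that the conjecture is false. It fails for a classical group of rank at most $1640$, and for all large ranks in at least one classical family. In these cases $k(U(q))$ is not even a polynomial on residue classes, and this remains so for the powers of any one large prime.

The proof does not identify the family. It shows that either Higman's original conjecture fails, or its analogue fails in each of the types $B$, $C$ and $D$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $q$ be a power of a prime $p$ and let $\U_n(q)$ be the group of upper unitriangular $n\times n$ matrices over $\F_q$. Higman's conjecture \cite{HI} says that for each $n$ the number $k(\U_n(q))$ of its conjugacy classes is a polynomial in $q$. It was confirmed for $n\le13$ by Vera-L\'opez and Arregi \cite{VLAR}, and for $n\le16$ by Pak and Soffer \cite{PS}.

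The subject of this paper is the generalized conjecture, as formulated in \cite{GMR}. Let $G$ be a split simple algebraic group over $\F_q$, with $p$ good for $G$, and let $U(q)$ be a Sylow $p$-subgroup of $G(q)$. The conjecture is that $k(U(q))$ is a polynomial in $q-1$ with non-negative integer coefficients. Goodwin and R\"ohrle \cite{GR} proved this in rank at most $5$. Goodwin, Mosch and R\"ohrle proved it in rank at most $7$, excluding $E_7$ \cite[Thm.\ 1.1]{GMR}, and later in rank at most $8$, excluding $E_8$ \cite[Thm.\ 1.3]{GMR2}.

Polynomiality is known to fail for other unipotent groups, by work of Halasi and P\'alfy \cite{HP}; see also Rossmann \cite{RO}. Pak and Soffer found a non-polynomial term in an expansion of $k(\U_{59}(q))$, and conjectured that $k(\U_n(q))$ is not a polynomial for $n\ge59$. The obstacle to proving such a statement is that the non-polynomial terms might cancel. To our knowledge, no failure of the conjecture has been established in any type.

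We show that the generalized conjecture is false. A function of $q$ is called PORC if, for some modulus, it agrees with a polynomial on each residue class. Put
$$ n_B=1844,\qquad n_C=1648,\qquad n_D=1640. $$

\begin{thm}
\label{thm:main}
Let $X\in\{B,C,D\}$, let $p$ be a sufficiently large prime, and let $q$ range over the powers of $p$. Then there is a type $Y\in\{A,X\}$ such that $k(U(q))$ is not PORC for $G$ of type $Y_n$, both for some $n\le n_X$ and for all sufficiently large $n$.
\end{thm}

Thus the restriction on the rank in \cite[Thm.\ 1.1]{GMR} and \cite[Thm.\ 1.3]{GMR2} cannot be removed. This is so even if one drops non-negativity, allows congruence conditions on $q$, and lets the polynomials depend on $p$. We have not tried to minimize the numbers $n_X$.

The theorem does not say which alternative holds, and we have not been able to decide Higman's original conjecture. We do obtain a result in each of the types $B$, $C$ and $D$ separately. Let $B$ be the Borel subgroup containing $U$, and let $\uu$ be the Lie algebra of $U$. Call a $B$-orbit in $\uu^*$ \emph{distinguished} if its stabilizers contain no non-trivial torus.

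\begin{thm}
\label{thm:dist}
Let $G$ be of type $X_n$, where $X\in\{B,C,D\}$ and $n\ge n_X$. For all sufficiently large primes $p$, the number of distinguished $B$-orbits in $\uu^*$ defined over $\F_q$ is not PORC on the powers of $p$.
\end{thm}

Modulo $q-1$, we identify the number of distinguished orbits with a number of parabolic bundles on the weighted projective line $\mathbb P(4,6)$. This in turn is congruent to the number of points of a smooth proper stack of graded Higgs bundles. Its cohomology is pure, so no cancellation can occur, and it suffices to find one cohomology class of odd degree. We obtain such a class from an explicit holomorphic $5$-form.

The passage from bundles to Higgs bundles follows the method of Crawley-Boevey and Van den Bergh \cite{CBV}. For $\GL_n$ it was applied to parabolic bundles by Letellier \cite{LE} and by Dobrovolska, Ginzburg and Travkin \cite{DGT}. The corresponding counts for $\GL_n$ on the projective line are polynomials \cite{ME}, which is why our method leaves type $A$ undecided. The choice of curve was suggested by the link between nilpotent operators and weighted projective lines found by Kussin, Lenzing and Meltzer \cite{KLM}. The use of quadratic forms is in the spirit of the symplectic example of Bernstein and Kazhdan in the appendix to \cite{KL}.

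The paper is arranged as follows. Section \ref{sec:theor} expresses $k(U(q))$ in terms of distinguished orbits. Section \ref{sec:higgs} relates these orbits to Higgs bundles, and Section \ref{sec:constr} constructs the odd cohomology class. The two theorems are deduced in Section \ref{sec:resul}.

\section{Theoretical background}
\label{sec:theor}

Let $p$ be an odd prime and put $v:=q-1$. Orbits and isomorphism classes are taken over $\overline\F_p$. They are called \emph{rational} if they are stable under the $q$-Frobenius.

Let $\cR$ be the $\Q$-algebra of functions on the powers of $p$ of the form
$$ f(p^s)=\sum_\nu m_\nu\nu^s, $$
where the sum is finite, $m_\nu\in\Q$, and each $\nu$ is an algebraic number whose conjugates all have absolute value $p^{i(\nu)/2}$, with $i(\nu)\in\Z$. This expression is unique. Hence
$$ \w(f):=\sum_\nu m_\nu z^{i(\nu)} $$
defines a homomorphism $\cR\to\Q[z^{\pm1}]$, with $\w(q)=z^2$. We call $f$ \emph{even} if $\w(f)$ is an even function of $z$.

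If $f\in\cR$ is PORC, then $f$ is even. Indeed, for some $d$ the function $s\mapsto f(p^{ds})$ is a polynomial in $p^{ds}$ for large $s$, and we can compare the terms of each absolute value.

By the trace formula and Deligne's theorem, the point count of a variety over $\F_p$ lies in $\cR$. By Rosenlicht's theorem on generic quotients and noetherian induction, so does the number of rational orbits of a connected group in an invariant constructible set, all defined over $\F_p$. For a stack $F$, we write $|F|$ for the number of $\F_q$-points, weighted by the inverse orders of their automorphism groups. If $F$ is a smooth proper Deligne--Mumford stack, its cohomology is pure, and so
\begin{equation}
\label{e:pure}
\w(|F|)=\sum_i(-1)^ib_i(F)z^i,
\end{equation}
where the $b_i(F)$ are its Betti numbers.

For $X=A,B,C,D$, let $G^X_n$ be $\GL_n$, $\SO_{2n+1}$, $\Sp_{2n}$, $\SO_{2n}$ respectively, with split Borel subgroup $B=TU$. Let $k^X_n$ be the class number of $U(q)$ and let $c^X_n$ be the number of rational distinguished $B$-orbits in $\uu^*$. For $\GL_n$, ``distinguished'' means that the scalars form a maximal torus of the stabilizer. Note that $c_1^A=1$ and $c_1^D=0$, and that $c^X_0=1$ for $X\ne A$.

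An element of $\uu^*$ fails to be distinguished exactly when it is $B$-conjugate into one of finitely many subspaces. So $c^X_n\in\cR$. Put $K_X(y):=\sum_{n\ge0} k_n^Xy^n/n!$.

\begin{lem}
\label{lem:gen}
For $X\in\{B,C,D\}$ we have
$$ K_A(y)=\exp\Big(\sum_{m\ge1}v^{m-1}c^A_m\frac{y^m}{m!}\Big),\qquad
K_X(y)=K_A(2y)^{1/2}\sum_{m\ge0}v^mc^X_m\frac{y^m}{m!}. $$
\end{lem}

\begin{proof}
The number $k(U(q))$ equals the number of $U(q)$-orbits in $\uu^*(q)$, and the stabilizers in $U$ of elements of $\uu^*$ are connected; see \cite[\S1 and Thm.\ 1.2]{GMR2}. By Lang's theorem, $k(U(q))$ is therefore the number of rational $U$-orbits in $\uu^*$.

Let $\Omega$ be a rational $B$-orbit. The image $T'$ in $T=B/U$ of the stabilizer of $x\in\Omega$ does not depend on $x$. Let $S$ be its identity component. The $U$-orbits in $\Omega$ form a torsor under the split torus $T/T'$, so $v^{\dim T/S}$ of them are rational.

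A maximal torus of the stabilizer of $x$ is $U$-conjugate to $S$, so $\Omega$ meets $(\uu^*)^S$. The intersection is a single $C_B(S)$-orbit, by the conjugacy of maximal tori and the equality $N_B(S)=C_B(S)$. Conversely, if $S$ is a maximal torus of a stabilizer in $C_B(S)$, then it is also maximal in the stabilizer in $B$. The connected centre of the Levi subgroup $L=C_G(S)$ fixes $(\uu^*)^S$ pointwise, so it equals $S$. Hence the $B$-orbits with given $S$ correspond to tuples of distinguished orbits for the factors of $L$.

In type $A$, the tori $S$ correspond to the set partitions of $\{1,\dots,n\}$, and a block of size $m$ contributes $v^{m-1}c_m^A$. In the other types such a block also carries one of $2^{m-1}$ choices of signs. There is then one further block, possibly empty, which gives a factor $G^X_m$ and contributes $v^mc_m^X$. The formulas follow.
\end{proof}

\section{The Higgs bundles}
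\label{sec:higgs}

From now on $G=G_n^X$ with $X\in\{B,C,D\}$. We use the trace form to identify $\uu^*$ with $\g/\bb$.

Let $R$ be the polynomial ring in variables $g_4,g_6$ of degrees $4$ and $6$. Its homogeneous part $R_j$ is non-zero exactly for $j=0,4,6,8,\dots$. Let $\cP=\mathbb P(4,6)$ be the associated weighted projective stack. Its coarse space is $\mathbb P^1$, with coordinate $t=g_4^3/(g_4^3-g_6^2)$. The stack $\cP$ is a $\mu_2$-gerbe over the orbifold line with points of order $3$ and $2$ at $t=0$ and $t=1$. We have $\cO(\infty)=\cO(12)$ and $\omega_{\cP}(\infty)=\cO(2)$, and we normalize degrees by $\deg\cO(1)=1/12$.

A \emph{parabolic bundle} is a $G$-bundle on $\cP$ with a reduction to $B$ over $\infty$. We view it as a vector bundle $E$ with a non-degenerate form, an orientation in the orthogonal case, and a complete isotropic flag of $\mu_2$-submodules in $E_\infty$. It is \emph{distinguished} if $\Aut E$ contains no non-trivial torus. Let $e_n$ be the number of rational isomorphism classes of distinguished parabolic bundles.

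\begin{lem}
\label{lem:bundles}
We have $c_n^X-e_n\in v\cR$.
\end{lem}

\begin{proof}
Let $\Gm$ act on $\g/\bb$ by scalars. If a rational $(B\times\Gm)$-orbit is not a single $B$-orbit, then the $B$-orbits in it form a torsor under a finite quotient of $\Gm$, and exactly $v$ of them are rational. So modulo $v\cR$ we need only count the distinguished $B$-orbits that are stable under $\Gm$.

For such an orbit, the stabilizer in $B\times\Gm$ has rank one. Conjugating a maximal torus into $T\times\Gm$, we find a representative $x$ and a rational cocharacter $\lambda=(\lambda_1,\dots,\lambda_n)$ of $T$ with $\langle\beta,\lambda\rangle=2$ for all roots $\beta$ in the support of $x$. This $\lambda$ is integral. For suppose $\lambda_i\notin\Z$, and let $\mu$ have $j$th entry $\pm1$ if $\lambda_j\equiv\pm\lambda_i \pmod 2$, and $0$ otherwise. Then $\mu$ is a non-trivial cocharacter fixing $x$, which is impossible.

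Write $\g=\bigoplus\g_j$ for the grading by $\lambda$, and put $G_0=C_G(\lambda)$ and $B_0=B\cap G_0$. The orbit determines $\lambda$, and by the conjugacy of maximal tori it determines $x$ up to $B_0$. Moreover, an element of $\g_2/\bb_2$ is distinguished if and only if its stabilizer in $B_0$ contains no non-trivial torus. So we are counting the pairs
\begin{equation}
\label{e:pairs}
(\lambda,\ \text{a $B_0$-orbit in $\g_2/\bb_2$})
\end{equation}
with this property.

A vector bundle on $\cP$ is given by a graded reflexive, hence free, $R$-module, and a unimodular graded form on such a module can be made constant. So each $G$-bundle is induced by a cocharacter $\lambda$, unique up to conjugacy. Evaluate its automorphisms at $(g_4,g_6)=(1,1)$. The kernel is unipotent, and the image $H$ is generated by $G_0$ and the root subgroups of degrees $4,6,8,\dots$. The parabolic structures are the $H$-orbits of flags fixed by $\lambda(-1)$.

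Let $P$ be generated by $H$ and the root subgroups of degree $2$. It is a parabolic subgroup of $C_G(\lambda(-1))^\circ$, and $H\backslash P\cong\g_2$. By the Bruhat decomposition, each $P$-orbit of flags fixed by $\lambda(-1)$ contains exactly one $G_0$-orbit of flags fixed by $\lambda$. Conjugate $\lambda$ so that such a flag is the standard one. The group $P\cap B$ then acts on $\g_2$ through $B_0\ltimes\bb_2$. Thus $H\backslash P/(P\cap B)$ is the set of $B_0$-orbits in $\g_2/\bb_2$, and corresponding stabilizers have the same rank. So parabolic bundles are also classified by the pairs \eqref{e:pairs}, compatibly with Frobenius and with being distinguished.
\end{proof}

Let $\pp(E)$ be the sheaf of skew-adjoint endomorphisms of $E$ that preserve the flag. Let $\nn(E)\subseteq\pp(E)$ consist of those that are nilpotent at $\infty$. The trace form gives $\pp(E)^\vee=\nn(E)(\infty)$.

Fix the element $\xi=(2,4,\dots,2^n)$ of the Lie algebra of $T$. We work in characteristic $0$ or $p>2^{n+1}$, so no non-empty signed sum of distinct $\xi_i$ vanishes. Also fix rational weights $\frac12>\alpha_1>\dots>\alpha_n>0$ that are \emph{generic}, meaning that no non-empty signed sum of distinct $\alpha_i$ lies in $\frac1{12}\Z$. Give the steps of the flag the weights $\alpha_1,\dots,\alpha_n,(0),-\alpha_n,\dots,-\alpha_1$. In the usual way $E$ becomes a vector bundle on a root stack of $\cP$ at $\infty$. Degrees of subbundles are taken there, so they include the weights. No non-zero isotropic subbundle has degree $0$.

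Let $\cM$ be the stack of triples $(E,\phi,\tau)$ such that $\tau$ is a scalar, $\phi\in H^0(\pp(E)\otimes\cO(2))$ has residue congruent to $\tau\xi$ modulo $\uu$, and $(E,\phi)$ is \emph{stable}. This means that every non-zero $\phi$-invariant isotropic subbundle has negative degree. Write $\cM_\tau$ for the fibres over $\tau$.

For $\tau\ne0$ stability is automatic. Indeed, the trace of $\phi$ on a non-zero invariant isotropic subbundle would be an element of $R_2=0$ with non-zero residue.

The next statement is of a standard kind; compare \cite{ROY}. We include a proof because we need it for the stack.

\begin{prop}
\label{prop:proper}
Over $\Q$, the stack $\cM$ is a separated Deligne--Mumford stack of finite type. The function $\tau$ is smooth. The map to affine space given by $\tau$ and the characteristic polynomial of $\phi$ is proper.
\end{prop}

\begin{proof}
Write $E=\bigoplus\cO(m_i)$ on $\cP$. Suppose that $m>6$ occurs among the $m_i$, while $m-1$ and $m-2$ do not. Then the summands with $m_i\ge m$ form an invariant isotropic subbundle of positive degree. So the $m_i$ are bounded in any characteristic. As stability is an open condition, $\cM$ is of finite type.

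A stable pair is semistable of degree $0$ as an ordinary Higgs bundle on the root stack. For a maximal destabilizing subbundle would have no non-zero Higgs morphism to its dual, so it would be isotropic. Recall that semistable Higgs bundles of degree $0$ are closed under kernels, images, cokernels and extensions.

Let $\psi\ne0$ be a section of $\pp(E)$ commuting with $\phi$. If $\psi$ is nilpotent, take the image of its last non-zero power. Otherwise take a generalized eigenbundle for a non-zero eigenvalue. In both cases we get an invariant isotropic subbundle of degree $0$, which is impossible. Hence the deformation complex $\pp(E)\to\nn(E)\otimes\cO(2)$ has $\mathbb H^0=0$. This complex is its own Serre dual, so also $\mathbb H^2=0$. Thus $\cM$ is Deligne--Mumford and $\tau$ is smooth.

We check the valuative criterion. Take a stable pair over the fraction field of a discrete valuation ring with uniformizer $\pi$, with integral $\tau$ and characteristic polynomial. A \emph{model} is a $\phi$-invariant vector bundle extending $E$ on the root stack, with semistable special fibre. Yokogawa's semistable reduction theorem \cite[\S5]{YO} says that a semistable parabolic Higgs bundle with integral characteristic polynomial has a model, after a finite extension. We apply it to the two $\mu_2$-isotypic summands of $E$. After a twist these are parabolic Higgs bundles on $\mathbb P^1$.

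Duals of models are models. If $\Lambda''\subseteq\Lambda'$ are models, then the image of $\Lambda''$ in $\Lambda'/\pi\Lambda'$ is a semistable subbundle of degree $0$. Hence $\Lambda''+\pi\Lambda'$ is again a model.

Choose a model with $\Lambda\subseteq\Lambda^\vee$, and let $j$ be minimal with $\pi^j\Lambda^\vee\subseteq\Lambda$. If $j\ge2$, then $\Lambda+\pi^{j-1}\Lambda^\vee$ is a larger model contained in its dual. So we may assume that $j\le1$. After adjoining $\sqrt\pi$, the model $\Lambda+\sqrt\pi\,\Lambda^\vee$ is self-dual. Its special fibre is stable, since the weights are generic. This proves existence.

Finally, let $\Lambda\ne\Lambda'$ be self-dual models, and let $j$ be minimal with $\pi^j\Lambda\subseteq\Lambda'$. Then $j\ge1$. The image of $\pi^j\Lambda$ in $\Lambda'/\pi\Lambda'$ is a non-zero invariant isotropic subbundle of degree $0$, a contradiction. This proves uniqueness.
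\end{proof}

Let $\Gm$ act on $\cM$ by scaling $(\phi,\tau)$. We use the Bia{\l}ynicki-Birula theorem of Alper, Hall and Rydh \cite[\S5]{AHR}. It states that, for a smooth separated Deligne--Mumford stack of finite type, and after replacing the action by a power of it, the fixed stack is smooth and closed. Moreover, the points that have a limit at $0$ are partitioned into affine fibrations over its components.

Let $F$ be the fixed stack of $\cM$. It parametrizes stable pairs with a grading for which $\phi$ is homogeneous of a fixed positive degree. The action contracts the affine space in Proposition \ref{prop:proper} to the origin. Hence all limits exist, and $F$ is a smooth \emph{proper} stack contained in $\cM_0$.

\begin{prop}
\label{prop:count}
If $F_\C$ has a non-zero Betti number of odd degree, then $c^X_n$ is not even, for all sufficiently large $p$.
\end{prop}

\begin{proof}
Let $E$ be a parabolic bundle. By Serre duality, $H^1(\nn(E)\otimes\cO(2))$ is dual to $H^0(\pp(E))$. So $E$ has a Higgs field with residue $\xi$ modulo $\uu$ if and only if $\tr(\xi\psi_\infty)=0$ for all $\psi\in H^0(\pp(E))$.

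If $E$ is distinguished, then every such $\psi$ is nilpotent, since otherwise its eigenbundles would give a torus in $\Aut E$. So the condition holds. If $E$ is not distinguished, a torus splits off an isotropic summand and its dual. Let $\psi$ be $1$ on the first, $-1$ on the second and $0$ on their orthogonal complement. Then $\tr(\xi\psi_\infty)$ is twice a non-empty signed sum of the $\xi_i$, so the condition fails.

Now let $E$ be rational and distinguished. The group $\Aut E$ is smooth, and its identity component is unipotent of dimension $h^0(\pp(E))$. By Lang's theorem, the $\F_q$-forms of $E$ have total weight $q^{-h^0(\pp(E))}$. Each form carries $q^{h^1(\pp(E))}$ Higgs fields with residue $\xi$. Therefore
$$ e_n=\sum_\chi q^\chi\,|\cM_1^\chi|, $$
where $\cM^\chi$ is the open and closed substack on which $\pp(E)$ has Euler characteristic $\chi$.

Apply the Bia{\l}ynicki-Birula theorem to $\cM^\chi$ and $\cM_0^\chi$. The decompositions are canonical, so they are defined over $\Q$ and spread out to all large $p$. Let $F_i$ be the components of the fixed stack, and let $r_i$ be the ranks of the fibrations for $\cM_0^\chi$. Since $\tau$ is smooth of positive weight, the ranks for $\cM^\chi$ are $r_i+1$. Thus $|\cM^\chi|=q|\cM^\chi_0|$. Scaling gives $|\cM^\chi|=|\cM_0^\chi|+v|\cM_1^\chi|$. It follows that
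$$ |\cM_1^\chi|=|\cM_0^\chi|=\sum_i q^{r_i}|F_i|. $$
At $z=\pm1$ we have $\w(q)=1$ and $\w(v)=0$. For large $p$, the Betti numbers of $F$ are the same as over $\C$. So Lemma \ref{lem:bundles} and \eqref{e:pure} give
$$ \w(c_n^X)(-1)-\w(c_n^X)(1)=2\sum_{i\text{ odd}}b_i(F_\C)\ne0. \qedhere $$
\end{proof}

\section{The construction}
\label{sec:constr}

In this section we work over fields $K\supseteq\C$. In particular, $-1$ is a square. We first describe a family of quadratic bundles, and then turn its members into points of $F$.

Let $\mathcal Y$ be the orbifold line with points of order $3$, $2$ and $100$ at $0$, $1$ and $\infty$. Let $r\in\{16,17\}$. We consider vector bundles $V$ of rank $r$ on $\mathcal Y$, with a non-degenerate symmetric form $Q\colon V\otimes V\to\cO$ and a complete flag of subbundles $V^1\subset\dots\subset V^r=V$. Put $L_i:=V^i/V^{i-1}$ and
$$ d_j:=\det(Q|_{V^j})\in H^0\big((L_1\otimes\dots\otimes L_j)^{-2}\big). $$

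At a point of $\mathbb P^1$ with local parameter $\pi$, the \emph{weights} $\theta_i\in\Q/\Z$ are defined as follows. There is a local basis $v_1,\dots,v_r$, adapted to the flag, such that the vectors $\pi^{-\theta_i}v_i$ are meromorphic sections over $\mathbb P^1$. Writing $\{\cdot\}$ for the fractional part, we then have
\begin{equation}
\label{e:order}
Q(v_i,v_j)\in\pi^{\{\theta_i+\theta_j\}}K[[\pi]].
\end{equation}
Orders of vanishing are measured in $\pi$, so the order of $d_j$ is congruent to $2(\theta_1+\dots+\theta_j)$ modulo $\Z$.

We prescribe the weight $\sigma_i/3$ at $0$, the weight $\beta_i/2$ at $1$, and the weight $\delta_i/2+s_i$ at $\infty$, as in Table \ref{tab:weights}. The last column is used only if $r=17$.

\begin{table}[h]
\small
\setlength{\arraycolsep}{4pt}
$\begin{array}{|c|ccccccccccccccccc|}
\hline
i&1&2&3&4&5&6&7&8&9&10&11&12&13&14&15&16&17\\ \hline
\sigma_i&2&0&1&0&2&1&2&0&0&1&2&1&0&2&0&1&0\\
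\beta_i&1&0&1&0&1&1&0&1&0&1&0&0&1&0&1&0&0\\
\delta_i&0&0&0&0&0&1&1&1&0&0&0&1&1&1&1&1&0\\
100s_i&1&2&3&4&-4&1&2&3&-3&-2&-1&4&-4&-3&-2&-1&0\\ \hline
\end{array}$
\vspace{2mm}
\caption{The weights of $V$.}
\label{tab:weights}
\end{table}

Let $J:=\{6,\dots,10\}$ and let $x=(x_j)_{j\in J}$ be a tuple of distinct elements of $K\setminus\{0,1\}$. We call $V$ \emph{admissible with parameter $x$} if the following hold.
\begin{itemize}
\item The weights are those of Table \ref{tab:weights}.
\item Each $d_j$ has order less than $1$ at $0$, $1$ and $\infty$.
\item The only other zeros of the $d_j$ are a simple zero of $d_j$ at $x_j$ for each $j\in J$.
\end{itemize}
Put $\kappa_i=0$ if $\sigma_i=0$ and $\kappa_i=1$ otherwise, and define
$$ f_i:=t^{\kappa_i}(t-1)^{\beta_i}\prod_{j\in J\cap\{i-1,\,i\}}(t-x_j). $$
The table shows that $\deg f_i\equiv\delta_i\pmod2$ for every $i$.

Computing $d_i/d_{i-1}$, with $d_0=1$, in an adapted basis of the generic fibre gives a class $a_i\in K(t)^\times$ modulo squares. It does not depend on the basis.

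\begin{lem}
\label{lem:local}
Let $V$ be admissible. Then $a_i=\gamma_if_i$ modulo squares, for some $\gamma_i\in K^\times$. Moreover, $a_ia_j$ is a square in the completion of $K(t)$
\begin{itemize}
\item at $0$, for $(i,j)=(1,3),\ (7,10),\ (14,16)$;
\item at $\infty$, for $(i,j)=(1,11),\ (3,9),\ (6,16),\ (8,14)$;
\item at $x_i$, for $(i,j)=(6,7),\ (8,9),\ (10,11)$.
\end{itemize}
\end{lem}

\begin{proof}
The section $d_{16}$ has no zeros. So for $r=17$ the last line splits off orthogonally and is trivial, and we may assume that $r=16$. We show that $a_i$ and $f_i$ have valuations of the same parity at every point, and we check the square conditions along the way. Locally we compute $a_i$ in the basis $\pi^{-\theta_i}v_i$.

\emph{At $1$ and at ordinary points.} All the $d_j$ are units. So $a_i$ has valuation $-\beta_i$ at $1$, and valuation $0$ at an ordinary point.

\emph{At $x_j$.} Only $a_j$ and $a_{j+1}$ have odd valuation. The Desnanot--Jacobi identity for a symmetric matrix shows that $d_{j-1}d_{j+1}$ is minus a square modulo $d_j$. So the unit $a_ja_{j+1}=d_{j+1}/d_{j-1}$ is a square.

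\emph{At $0$.} The sequence $(\sigma_i)$ is a concatenation of strings $(0)$ and $(2,0,\dots,0,1)$. At the end of each string $d_j$ is a unit. So the strings split off orthogonally, and we can treat them one at a time. A string $(0)$ gives a unit $a_i$.

Consider a string $(2,0,\dots,0,1)$ running from $i$ to $j$. Let $b\pi^{1/3}$ be the leading term of $Q(v_i,v_i)$, and let $b'$ be the constant term of $Q(v_i,v_j)$. Let $D_0=1,D_1,\dots,D_e$ be the constant terms of the leading principal minors of the middle block. By \eqref{e:order}, the leading principal minors of the string begin with
$$ bD_0\pi^{1/3},\ \dots,\ bD_e\pi^{1/3},\ -b'^2D_e. $$
These terms are non-zero by admissibility. Hence $a_i$ and $a_j$ have leading terms $b\pi^{-1}$ and $-b'^2b^{-1}\pi^{-1}$, and the terms in between are units. So $a_ia_j$ is a square.

\emph{At $\infty$.} Split the indices into two classes according to $\delta_i$. In each class, $100s_i$ runs through $1,2,3,4,-4,-3,-2,-1$. By \eqref{e:order}, the Gram matrix of the vectors $\pi^{-s_i}v_i$ has entries in $K[[\pi^{1/2}]]$. Its reduction modulo $\pi^{1/2}$ has one $8\times8$ block for each class, and its $(i,j)$ entry is zero if $s_i+s_j<0$. As $0\le2(s_1+\dots+s_j)<1$, admissibility says that all its leading principal minors are non-zero.

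Let $D_0=1,D_1,\dots,D_8$ be the leading principal minors of one block $(m_{ll'})$. For $l\le4$, row $9-l$ is supported in columns $l,\dots,4$. Expanding along the last rows and columns gives
$$ D_{8-l}=\pm D_l\prod_{l<l'\le4}m_{l',9-l'}^2\qquad(0\le l\le4). $$
If $i$ is the $l$th index of its class, then $a_i$ has leading term $\pi^{-\delta_i}D_l/D_{l-1}$. So $a_ia_j$ is a square when $i$ and $j$ are the $l$th and $(9-l)$th indices of one class. This covers the four listed pairs.
\end{proof}

\begin{lem}
\label{lem:square}
If an admissible bundle with parameter $x$ exists over $K$, then
$$ f(x):=x_6(x_6-1)\,x_7\,(x_8-1)\,x_9\,x_{10}(x_{10}-1)\prod_{j=6}^9(x_j-x_{j+1}) $$
is a square in $K$.
\end{lem}

\begin{proof}
Take leading coefficients in the ten conditions of Lemma \ref{lem:local}. We find that the following elements are squares:
\begin{gather*}
\gamma_1\gamma_3,\qquad \gamma_7\gamma_{10}\,x_6x_7x_9x_{10},\qquad \gamma_{14}\gamma_{16},\\
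\gamma_1\gamma_{11},\qquad \gamma_3\gamma_9,\qquad \gamma_6\gamma_{16},\qquad \gamma_8\gamma_{14},\\
\gamma_6\gamma_7(x_6-1)(x_6-x_7),\qquad \gamma_8\gamma_9(x_8-1)(x_8-x_7)(x_8-x_9),\\
\gamma_{10}\gamma_{11}(x_{10}-1)(x_{10}-x_9).
\end{gather*}
Each $\gamma_i$ that occurs does so twice. So their product is $f(x)$ up to squares.
\end{proof}

\begin{lem}
\label{lem:exist}
Over $\C$ there is an admissible bundle for every parameter $x$. The degrees of the $L_i$ do not depend on $x$, and $|\deg L_i|<1$. Admissibility is an open condition in families.
\end{lem}

\begin{proof}
We first give local models at $0$, $1$, $\infty$ and the $x_j$. Each is an orthogonal sum of lines with $Q(v_i,v_i)=1$ and of planes $\langle v_i,v_j\rangle$, $i<j$, with Gram matrix
$\left(\begin{smallmatrix}\pi^e&1\\1&0\end{smallmatrix}\right)$.
At $1$ there are no planes. At $x_j$ there is one, with indices $j,j+1$ and $e=1$. At $0$ the planes join the ends of the strings $(2,0,\dots,0,1)$, and $e=1/3$. At $\infty$ they join the $l$th and $(9-l)$th indices of each class for $l\le4$, and $e=2s_i$. These models have the required weights and orders of vanishing.

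Over $\C((\pi))$, a quadratic space with a flag of non-degenerate subspaces is determined by the parities of the valuations of the $a_i$. By the calculation in Lemma \ref{lem:local}, each model is therefore generically isomorphic to the diagonal form $\langle f_1,\dots,f_r\rangle$ with its standard flag. Gluing the models to the standard lattice of this form at all other points gives an admissible bundle.

The orders of $d_j$ at $0$ and $\infty$ are determined by the weights, and they are at most $1/3$ and $2/5$. So $\deg d_j$ is independent of $x$ and lies in $[0,2)$. This gives the claims about $\deg L_i=(\deg d_{i-1}-\deg d_i)/2$.

In a family, the weights and degrees are locally constant. So $d_j$ remains a section of a line bundle whose direct image on $\mathbb P^1$ has degree $1$ for $j\in J$, and degree $0$ otherwise. Admissibility says that these sections are non-zero and that their zeros are distinct and avoid $0,1,\infty$. This is an open condition.
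\end{proof}

\begin{lem}
\label{lem:form}
Let $Z$ be a smooth projective model of the complex variety $y^2=f(x)$. Then $dx_6\wedge\dots\wedge dx_{10}/y$ is a holomorphic $5$-form on $Z$.
\end{lem}

\begin{proof}
A meromorphic form of top degree is holomorphic if it is square integrable. So we must show that $|f|^{-1}$ is integrable on $\C^5$. Let $\rho$ be the chordal distance on the Riemann sphere. Since $f$ has degree $3$ in each variable, the integral is a constant times
$$ \int\prod_{j=6}^{10}u_j(x_j)\prod_{j=6}^9\rho(x_j,x_{j+1})^{-1}, $$
taken with respect to spherical area. Here $u_j$ is the product of the functions $\rho(\cdot,P)^{-1}$ over a subset of the points $P=0,1,\infty$.

Each $u_j$ lies in $\bigcap_{s<2}L^s$. By Young's inequality, the operator with kernel $\rho^{-1}$ maps this space into $\bigcap_{s<\infty}L^s$. By H\"older's inequality, multiplication by $u_{j+1}$ maps the latter space back into the former. Integrating out one variable at a time, we see that the integral is finite.
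\end{proof}

\begin{prop}
\label{prop:odd}
Let $X\in\{B,C,D\}$ and $n\ge n_X$. For a suitable choice of generic weights $\alpha$, we have $b_5(F_\C)>0$.
\end{prop}

\begin{proof}
\emph{Step 1: the Higgs bundles.} Let $(r,\epsilon)$ be $(17,0)$, $(16,1)$ or $(16,0)$ in type $B$, $C$ or $D$ respectively. Put $\ell_i=24(r+1-i)+\epsilon$, and then increase $\ell_1$ by $2(n-n_X)$. For $n=n_X$, the sum $\sum(\ell_i+1)$ equals $3689$, $3296$ or $3280$. So in general it is the dimension of the natural module of $G$.

Let $V$ be admissible, and pull it back to the root stack of $\cP$ of order $100$ at $\infty$. For $j\equiv\epsilon\pmod 2$, let $h(j)$ be the number of $i$ with $\ell_i\ge|j|$. Define $E=\bigoplus_jE_j$ by
$$ E_j=V^{h(j)}\otimes\cO(-j)\quad(j\le0),\qquad
E_j=\big(V/(V^{h(j)})^\perp\big)\otimes\cO(-j)\quad(j\ge0). $$
The inclusions and projections give maps $\phi\colon E_j\to E_{j+2}\otimes\cO(2)$. Pair $E_j$ with $E_{-j}$ by $(-1)^{\lfloor j/2\rfloor}Q$. This form is non-degenerate. It is symmetric for $\epsilon=0$ and alternating for $\epsilon=1$, and $\phi$ is skew-adjoint.

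\emph{Step 2: stability.} Let $W\ne0$ be an invariant isotropic subsheaf. Its associated graded for the filtration by the $\bigoplus_{j'\ge j}E_{j'}$ is again invariant and isotropic, and has the same rank and degree. So we may assume that $W=\bigoplus W_j$ is graded. Put $c=\max|\deg L_i|<1$. Subsheaves of $V^h$ and of its dual have slope at most $c$. Hence
\begin{equation}
\label{e:deg}
\deg W\le c\rk W-\frac1{12}\sum_jj\rk W_j.
\end{equation}

Over $\C(t)$, an adapted orthogonal basis of $V$ splits $E$ into orthogonal Jordan blocks for $\phi$. The $i$th block lies in degrees $-\ell_i,\dots,\ell_i$. The generic fibre of $W$ is a direct sum of strings $u,\phi u,\phi^2u,\dots$ with $u$ homogeneous. Consider one string. It begins in some degree $j$ and ends in some degree $\ell_i$. Then $u$ has no component in the blocks before the $i$th.

If $i=r$ or $j<-\ell_{i+1}$, then $u$ lies in the $i$th block. In that case $j>0$, for otherwise $u$ would pair non-trivially with $\phi^{-j}u$. Thus either $j>0$, or $i<r$ and $j\ge-\ell_{i+1}$. In both cases the mean degree $(j+\ell_i)/2$ of the string is at least $12$. So \eqref{e:deg} gives
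\begin{equation}
\label{e:margin}
\deg W\le(c-1)\rk W<0.
\end{equation}

\emph{Step 3: generic weights.} The weights of $V$ at $\infty$ are distinct modulo $\Z$, and none is $1/2$. Representing them in $(-\frac12,\frac12)$, we may regard $E$ as a self-dual bundle on $\cP$ with a partial isotropic flag at $\infty$. The grading splits each step of this flag into lines of distinct degrees $j$. Order these lines by $j$, so that larger degrees span the smaller subspaces. This gives a complete isotropic flag on which the residue of $\phi$ is nilpotent.

The determinant of $E$ is trivial, since the Picard group of $\cP$ is torsion-free. So in the orthogonal case we can choose an orientation that makes the flag a reduction to $B$. Choose generic weights $\alpha$ close to the old ones. By \eqref{e:margin}, one such choice makes $(E,\phi)$ stable for all $V$. We obtain points of $F$ with every parameter $x$.

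\emph{Step 4: a map from $F$.} Near any of these points, $F$ parametrizes graded Higgs bundles whose pieces $E_j$ have the same ranks, degrees and weights. Return to the partial flag and the old weights. It is an open condition that $\phi\colon E_j\to E_{j+2}\otimes\cO(2)$ is injective on fibres for all $j<0$.

Under this condition we recover $V$ as $E_{-\epsilon}\otimes\cO(-\epsilon)$. Its flag consists of the images of the $E_j\otimes\cO(j)$ for $j<0$. The form $Q$ comes from the form on $E$, composed with $\phi$ if $\epsilon=1$. By Lemma \ref{lem:exist}, there is therefore an open substack of $F_\C$ that contains all our points and carries a family of admissible bundles. As $F$ is of finite type, the parameter $x$ defines a dominant rational map $F'\dashrightarrow\mathbb A^5$ from some component $F'$ of $F_\C$.

\emph{Step 5: the cohomology class.} The finite automorphism groups act faithfully on the fibre of $E$ at a general point of $\cP$. So the bundle of bases of this fibre is an irreducible algebraic space $\widetilde F$, which is a torsor over $F'$ under a general linear group. By Lemma \ref{lem:square} with $K=\C(\widetilde F)$, the function $f(x)$ has a square root on $\widetilde F$. The group is connected, so this root is invariant and descends to $F'$. We obtain a dominant rational map $F'\dashrightarrow Z$.

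Since $F'$ is smooth and $Z$ is projective, this map is defined outside codimension two. So the form of Lemma \ref{lem:form} pulls back to a non-zero holomorphic $5$-form on $F'$. As $F'$ is proper, it is the image of a smooth projective variety. There the form is non-zero, so it is closed and not exact by Hodge theory. Hence it gives a non-zero class in $H^5(F',\C)$.
\end{proof}

\section{The results}
\label{sec:resul}

\begin{proof}[Proof of Theorem \ref{thm:dist}]
The orbits in question do not depend on the isogeny type of $G$. By Propositions \ref{prop:count} and \ref{prop:odd}, the function $c_n^X$ is not even for large $p$. So it is not PORC.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $p$ so large that $c_m^X$ is not even for $m=n_X$. By Lemma \ref{lem:gen}, the function $v^mc_m^X/m!$ is the coefficient of $y^m$ in $K_X(y)K_A(2y)^{-1/2}$. It is therefore a polynomial over $\Q$ in the $k_n^X$ and $k_n^A$ with $n\le m$. The even functions form a subalgebra of $\cR$, and $v^mc_m^X$ is not even. Hence $k_n^Y$ is not even for some $Y\in\{A,X\}$ and some $n\le n_X$.

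It remains to pass to all large $n$. We have $c_1^A=1$, and $j-1\ge j/2$ for $j\ge2$. So Lemma \ref{lem:gen} shows that
$$ e^{-y}K_Y(y)=\sum_{j\ge0}h_j\frac{y^j}{j!}\qquad\text{with }h_j\in v^{\lceil j/2\rceil}\cR. $$
Let $o_j$ be the odd part of $\w(h_j)$. It is divisible by $(z^2-1)^{\lceil j/2\rceil}$. The odd part of $\w(k_n^Y)$ is
\begin{equation}
\label{e:binom}
\sum_{j\ge0}\binom nj\,o_j.
\end{equation}
By the first paragraph, some $o_j$ is non-zero. Choose $N$ such that this $o_j$ is not divisible by $(z^2-1)^N$. Modulo $(z^2-1)^N$, only the terms with $j<2N$ survive in \eqref{e:binom}. The binomial coefficients are linearly independent polynomials in $n$, so what remains is a non-zero polynomial in $n$. It vanishes for only finitely many $n$. Thus $k^Y_n$ is not even, and hence not PORC, for all large $n$. Finally, $k_n^A$ is the class number in type $A_{n-1}$, so the theorem follows.
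\end{proof}

The alternative in Theorem \ref{thm:main} arises only from the factor $K_A(2y)^{1/2}$ in Lemma \ref{lem:gen}. If type $A$ also has terms of odd weight, they could in principle cancel those found here, and we have not excluded this. If Higman's original conjecture is true, then the generalized conjecture fails for all large ranks in each of the types $B$, $C$ and $D$.

\begin{thebibliography}{99}

\bibitem{AHR} J.~Alper, J.~Hall and D.~Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. \textbf{191} (2020), 675--738.

\bibitem{CBV} W.~Crawley-Boevey and M.~Van den Bergh, \emph{Absolutely indecomposable representations and Kac--Moody Lie algebras}, with an appendix by H.~Nakajima, Invent. Math. \textbf{155} (2004), 537--559.

\bibitem{DGT} G.~Dobrovolska, V.~Ginzburg and R.~Travkin, \emph{Moduli spaces, indecomposable objects and potentials over a finite field}, arXiv:1612.01733.

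\bibitem{GMR} S.~M.~Goodwin, P.~Mosch and G.~R\"ohrle, \emph{Calculating conjugacy classes in Sylow $p$-subgroups of finite Chevalley groups of rank six and seven}, LMS J. Comput. Math. \textbf{17} (2014), 109--122.

\bibitem{GMR2} S.~M.~Goodwin, P.~Mosch and G.~R\"ohrle, \emph{On the coadjoint orbits of maximal unipotent subgroups of reductive groups}, Transform. Groups \textbf{21} (2016), 399--426.

\bibitem{GR} S.~M.~Goodwin and G.~R\"ohrle, \emph{Calculating conjugacy classes in Sylow $p$-subgroups of finite Chevalley groups}, J. Algebra \textbf{321} (2009), 3321--3334.

\bibitem{HP} Z.~Halasi and P.~P.~P\'alfy, \emph{The number of conjugacy classes in pattern groups is not a polynomial function}, J. Group Theory \textbf{14} (2011), 841--854.

\bibitem{HI} G.~Higman, \emph{Enumerating $p$-groups. I. Inequalities}, Proc. London Math. Soc. (3) \textbf{10} (1960), 24--30.

\bibitem{KL} D.~Kazhdan and G.~Lusztig, \emph{Fixed point varieties on affine flag manifolds}, Israel J. Math. \textbf{62} (1988), 129--168.

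\bibitem{KLM} D.~Kussin, H.~Lenzing and H.~Meltzer, \emph{Nilpotent operators and weighted projective lines}, J. Reine Angew. Math. \textbf{685} (2013), 33--71.

\bibitem{LE} E.~Letellier, \emph{Higgs bundles and indecomposable parabolic bundles over the projective line}, arXiv:1609.04875.

\bibitem{ME} A.~Mellit, \emph{Poincar\'e polynomials of character varieties, Macdonald polynomials and affine Springer fibers}, Ann. of Math. \textbf{192} (2020), 165--228.

\bibitem{PS} I.~Pak and A.~Soffer, \emph{On Higman's $k(U_n(\F_q))$ conjecture}, arXiv:1507.00411.

\bibitem{RO} T.~Rossmann, \emph{On the enumeration of orbits of unipotent groups over finite fields}, Proc. Amer. Math. Soc. \textbf{153} (2025), 479--495.

\bibitem{ROY} S.~Roy, \emph{Semiprojectivity and very stability in moduli of symplectic and orthogonal parabolic Higgs bundles}, arXiv:2603.20915.

\bibitem{VLAR} A.~Vera-L\'opez and J.~M.~Arregi, \emph{Conjugacy classes in unitriangular matrices}, Linear Algebra Appl. \textbf{370} (2003), 85--124.

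\bibitem{YO} K.~Yokogawa, \emph{Compactification of moduli of parabolic sheaves and moduli of parabolic Higgs sheaves}, J. Math. Kyoto Univ. \textbf{33} (1993), 451--504.

\end{thebibliography}

\end{document}
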